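\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\fail}{\mathrm{fail}}
\newcommand{\Draw}{\mathrm{Draw}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tO}{\widetilde O}

\title{Making Any Robust Estimator\\ Differentially Private in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

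\begin{document}
\maketitle

\begin{abstract}
Subsample-and-aggregate makes any estimator differentially private, but for a $D$-dimensional parameter it multiplies the sample complexity by about $\sqrt D$. We show that robustness to outliers is enough to avoid this loss, by a black-box transformation that runs in polynomial time. Fix any constant $\gamma>0$. An estimator in $\R^D$ that uses $n$ samples and tolerates an $\eta$ fraction of adversarial corruptions becomes an $(\eps,\delta)$-private estimator that uses $\tO((nD^\gamma+D/\eta)/\eps)$ samples and has the same Euclidean error up to a constant factor. A robust density estimator that uses $n$ samples becomes a private one that uses $\tO(n^{1+\gamma}/\eps)$ samples, for an arbitrary class of densities. Neither result needs bounds on the unknown parameters. With unbounded computation we also obtain the bound $\tO(V/\alpha^2\eps)$ for learning any class of Yatracos dimension $V$ to error $\alpha$, and $\tO(kd^2/\alpha^2\eps)$ for privately and robustly learning arbitrary mixtures of $k$ Gaussians in $\R^d$.
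\end{abstract}

\tableofcontents

\section{Introduction}

Mixtures of Gaussians have long been a test case for statistical estimation under differential privacy~\cite{DMNS06}. Nissim, Raskhodnikova and Smith~\cite{NRS07} learned them by \emph{subsample-and-aggregate}: run a non-private estimator on disjoint parts of the data, then combine the answers privately. This method is efficient and treats the estimator as a black box. However, it needs about $\sqrt D/\eps$ parts when there are $D$ parameters.

Kamath, Sheffet, Singhal and Ullman~\cite{KSSU19} set out to remove that dimension-dependent factor, while depending only weakly on prior bounds on the parameters. They did so for well-separated mixtures by redesigning the steps of the Achlioptas--McSherry algorithm~\cite{AM05}. Much of private statistics has since pursued the same two goals, one problem at a time.

One general route is known. Estimators that are robust to outliers can be made private with few additional samples~\cite{HKMN23,AUZ23}. These transformations ask how many data points must change before the estimator gives a specified answer, which takes exponential time for a black box. They have been made efficient for particular estimators, chiefly those based on sum-of-squares programs. They also use a volume bound on the parameter space, which is hard to obtain even for mixtures of Gaussians~\cite{AMN24}.

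We give a transformation from robustness to privacy with three properties:
\begin{itemize}
\item It runs in polynomial time and accesses the estimator only by running it.
\item For estimators that tolerate $\Omega(D)$ corrupted points, it replaces the factor $\sqrt D$ by $D^\gamma$, for an arbitrarily small constant $\gamma>0$.
\item It needs no range or volume bound, and so also applies to density estimation for arbitrary classes.
\end{itemize}
To our knowledge, no earlier transformation has the first two properties together.

\subsection{Problem Formulation}

We use the strong contamination model. A dataset $x'$ is an \emph{$\eta$-corruption} of $x\in\cX^n$ if it results from replacing at most $\eta n$ entries of $x$ and reordering.

\begin{definition}[Robust estimator]\label{def:robust}
Let $A$ be a randomized map from $\cX^n$ to a metric space, let $P$ be a distribution on $\cX$, and let $\theta$ be a target. Put
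\[
\fail(x)=\sup\big\{\Pr[\mathrm{dist}(A(x'),\theta)>\alpha]\;:\;x'\text{ is an $\eta$-corruption of }x\big\}.
\]
We call $A$ \emph{$(n,\eta,\alpha,\beta)$-robust for $(P,\theta)$} if $\E_{X\sim P^n}[\fail(X)]\le\beta$. We omit $\beta$ when it equals $1/10$.
\end{definition}

All $\eta<1/n$ give the same definition, so we assume $\eta\ge 1/(2n)$. Any accurate estimator is robust with $\eta=1/(2n)$ once it shuffles its input.

We consider two metric spaces. In \emph{parameter estimation}, the output lies in $\R^D$ with the Euclidean distance. In \emph{density estimation}, the output is a probability density on a $\sigma$-finite measure space $\cY$, and the distance is total variation.

Our transformations are given $A,n,\eta,\alpha$, and know nothing about $P$ or $\theta$. They are private on all datasets, whether or not $A$ is robust. Running time counts real-number operations, standard random draws, calls to $A$, and requests to sample from or evaluate a density returned by $A$. As is customary, we assume that the suprema and minimizers we use are measurable. Throughout, $\eps\in(0,1]$ and $\delta\in(0,1/2]$. The notation $\tO$ hides factors polylogarithmic in the size parameters, in $1/\delta$, and, for density estimation, in $1/\alpha$.

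\subsection{Our Contributions}

\begin{theorem}[Parameter estimation]\label{thm:param}
Fix $\gamma>0$. For every estimator $A$ with values in $\R^D$, there is a polynomial-time $(\eps,\delta)$-differentially private algorithm that uses
\[
\tO\left(\frac n\eps\left(D^\gamma+\sqrt{\frac{D}{\eta n}}\right)\right)\le\tO\left(\frac{nD^\gamma+D/\eta}{\eps}\right)
\]
samples and has the following guarantee. If $A$ is $(n,\eta,\alpha)$-robust for $(P,\theta)$, then on samples from $P$ the output is within $O(\alpha)$ of $\theta$ with probability at least $1-\delta$. This remains true if an $\eta/240$ fraction of the samples is corrupted.
\end{theorem}

High-dimensional robust estimators typically have $\eta n=\Omega(D)$, in which case the overhead is $\tO(D^\gamma/\eps)$. No general transformation can have overhead below $\widetilde\Omega(1/\eps)$. Indeed, a Gaussian mean can be estimated robustly to constant error from $O(D)$ samples, while privacy with small $\delta$ requires $\widetilde\Omega(D/\eps)$ samples~\cite{KLSU19}.

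\begin{theorem}[Density estimation]\label{thm:density}
Let $\mathcal F$ be any class of densities. Suppose that for each $\eta\ge\alpha$ we have an estimator that is $(n,\eta,O(\eta))$-robust for $(f,f)$, for all $f\in\mathcal F$. Then $\mathcal F$ can be learned to error $O(\alpha)$, with probability at least $1-\delta$ and under $(\eps,\delta)$-differential privacy,
\begin{enumerate}
\item[(a)] from $\tO(n^{1+\gamma}/\eps)$ samples in polynomial time, for any fixed $\gamma>0$; and
\item[(b)] from $\tO((n+\alpha^{-2})/\eps)$ samples with unbounded computation.
\end{enumerate}
\end{theorem}

The best previous reduction for general classes is quadratic in $n$~\cite{AAB26}, under a weaker robustness assumption discussed below. For the problem that motivated~\cite{KSSU19}, we obtain the following.

\begin{corollary}[Gaussian mixtures]\label{cor:gmm}
Let $P$ be within total variation distance $\alpha$ of a mixture of $k$ nondegenerate Gaussians in $\R^d$. There is an $(\eps,\delta)$-differentially private algorithm that takes $\tO(kd^2/\alpha^2\eps)$ samples from $P$, of which an $\alpha/240$ fraction may be corrupted, and with probability at least $1-\delta$ outputs a $k$-mixture within distance $O(\alpha)$ of $P$.
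\end{corollary}

This algorithm is not efficient, but it needs no separation or boundedness. For constant $\eps$, it matches the non-private sample complexity $\widetilde\Theta(kd^2/\alpha^2)$~\cite{ABH20}.

Our efficient bounds are asymptotic. The exponent of the running time is $O(1/\gamma)$, and the exponent of the hidden logarithms is $2^{O(1/\gamma)}$. We do not know whether polylogarithmic overhead can be achieved in polynomial time.

\medskip
All three results come from privately generating synthetic data and running a robust estimator on it. We represent a density by the indicator of the region under its graph, which is a unit vector in $L^2$. From an average of such vectors, one synthetic point can be released at a privacy cost proportional to the \emph{squared} $L^2$ sensitivity of the average (Section~\ref{sec:draw}). To release $n$ points we therefore want sensitivity about $1/\sqrt n$. We obtain it in two phases.

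\medskip\noindent\emph{Phase I.} In Section~\ref{sec:warm} we ignore running time. We take the convex hull of the estimates on all nearby datasets, choose its point of smallest norm, and average over the radius of the neighborhood.

\medskip\noindent\emph{Phase II.} In Section~\ref{sec:main} we average the estimator over random, overlapping subsamples. The total squared influence of the data points on this average is small, but a few points may be very influential. It is natural to keep an account for each point and discard the point when its account runs out. This alone is not private, because one point can determine the influence of many others, and discarding those can set off a cascade.

We instead keep a noisy account for every \emph{set} of at most $\lceil1/\gamma\rceil$ points, with smaller budgets for larger sets. When a set exhausts its budget, its members may no longer all appear in the same subsample. The key step is to enforce these rules with Shearer's measure from the Lov\'asz Local Lemma. Under this measure, a rule involving point $i$ has exactly no effect on the joint distribution of the other points. No cascade can then occur. The rules involve few points in total, so robustness preserves accuracy.

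\subsection{Related Work}

Efficient private algorithms for separated mixtures were developed further in~\cite{CKM21,CCd23,AAL23}. For arbitrary mixtures, Ashtiani, Majid and Narayanan~\cite{AMN24} use roughly $kd^2+k^{1.5}d^{1.75}+k^2d$ samples in the realizable case. When $d$ is large, their joint dependence on $\alpha$ and $\eps$ is better than ours. For misspecified mixtures, the known bound is $\tO(k^2d^4/\alpha^2\eps)$~\cite{AAL24}.

The closest work on density estimation is by Afzali et al.~\cite{AAB26}, who prove that every learnable class is privately learnable. They turn an agnostic learner that uses $n$ samples into a private one that uses $\tO(n^2/\eps)$. They too learn from private synthetic data, and the region under the graph of a density underlies the coupling~\cite{AS19} they use. They need robustness only to misspecification, and they do not need a dominating measure. For dominated classes, their weaker robustness assumption gives $\tO(n^{3/2}/\eps)$ by our method (see the end of Section~\ref{sec:warm}). Some assumption beyond learnability at a fixed accuracy is necessary~\cite{BKMS24}. Private sampling as a goal in itself was introduced in~\cite{RSSS21}.

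The link between robustness and privacy goes back to Dwork and Lei~\cite{DL09}. Besides~\cite{HKMN23,AUZ23}, it is used in~\cite{KMV22} to make specific convex relaxations private. Private evaluation of real-valued black boxes is studied in~\cite{LRSS25,SS26}, with a polynomial-time method for monotone statistics in~\cite{BLMS26}. Afzali, Ashtiani and Smith~\cite{AAS26} study private evaluation of high-dimensional functions; we have not compared their bounds with ours in detail.

Several of our tools are borrowed. The average-case stability of bagging is due to Soloff, Barber and Willett~\cite{SBW24}. Per-individual privacy budgets appear in~\cite{FZ21,KMS21}, and we maintain our accounts with the tree counters of~\cite{DNPR10,CSS11}. Shearer's measure comes from~\cite{She85}. For hypergraphs, its existence follows from the zero-free regions of~\cite{GMP24,BB23}. We compute it by correlation decay, following~\cite{Wei06,HSV18}.

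\section{Preliminaries}

\subsection{General Preliminaries}

\begin{definition}[Synthesizer]\label{def:synth}
Fix a density estimator $A$ and parameters $n,\eta,\alpha,\eps,\delta$. An \emph{$m$-synthesizer} for $A$ is an $(\eps,\delta)$-differentially private algorithm with output $Y\in\cY^m$ and the following property. Suppose $A$ is $(n,\eta,\alpha)$-robust for $(P,f)$, and the input is an $(\eta/240)$-corruption of an i.i.d.\ sample from $P$. Then $Y$ can be coupled with $Y^\circ\sim f^m$ so that, with probability at least $1-\delta$, they differ in at most $60\alpha m+\ln(2/\delta)$ positions.
\end{definition}

This requirement is vacuous unless $\alpha<1/60$, which we assume. Fix an integer constant $\ell\ge1$, and set
\[
L=\left\lceil C\ln\frac{2nm}{\alpha\delta}\right\rceil,\qquad M=10(m+L),
\]
where $C$ is sufficiently large in terms of $\ell$. Every sample size and every number of steps below, before the final subsampling, is a fixed polynomial in $n,m,L,1/\alpha$. We may therefore assume that each is at most $e^{L/100}$. We call a probability \emph{negligible} if it is $O(e^{-L/4})$. Negligible probabilities are at most $\delta/2$.

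The following standard boosting step is proved in Appendix~\ref{app:boost}.

\begin{lemma}\label{lem:boost}
In either metric space, an $(n,\eta,\alpha)$-robust estimator can be converted, with polynomial overhead, into an $(L^2n,\eta/10,4\alpha,e^{-2L})$-robust estimator.
\end{lemma}

\subsection{Privacy Preliminaries}

Two laws $P,Q$ are \emph{$(\eps,\delta)$-close} if $P(E)\le e^\eps Q(E)+\delta$ and $Q(E)\le e^\eps P(E)+\delta$ for all events $E$. An algorithm is \emph{$(\eps,\delta)$-differentially private} (DP) if its output laws are $(\eps,\delta)$-close on any two datasets that differ in one entry.

We use two standard facts. First, closeness parameters add under adaptive composition. Second, running an $(\eps_0,\delta)$-DP algorithm on a uniformly random $\kappa$ fraction of the data is $(\kappa(e^{\eps_0}-1),\kappa\delta)$-DP~\cite{BBG18}.

We track privacy with a truncated R\'enyi divergence. Say that $P$ has \emph{cost at most $\rho$} against $Q$ if there is an exceptional set $\cB$ such that
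\[
P(\cB)\le e^{-L}\qquad\text{and}\qquad\int_{\cB^c}\left(\frac{dP}{dQ}\right)^{L}dP\le e^{L\rho}.
\]
A direct calculation shows that $\cN(a,\sigma^2)$ has cost at most $L(a-a')^2/\sigma^2$ against $\cN(a',\sigma^2)$. The next lemma is a form of the R\'enyi filter~\cite{FZ21}.

\begin{lemma}\label{lem:comp}
Let $P,Q$ be laws of sequences of length at most $e^{L/100}$. Suppose that, given any prefix, the $t$-th entry under $P$ has cost at most $\rho_t$ against the $t$-th entry under $Q$, where $\rho_t$ may depend on the prefix. If $P[\sum_t\rho_t>1]$ is negligible, then $P(E)\le e^2Q(E)+O(e^{-L/4})$ for every event $E$.
\end{lemma}

\begin{proof}
Let $r_t$ be the conditional likelihood ratio of the $t$-th entry. Let $W=\prod_t r_t^Le^{-L\rho_t}$ if no entry is exceptional, and let $W=0$ otherwise. Conditioning step by step gives $\E_PW\le1$, so $P[W>e^L]\le e^{-L}$. Hence, except with negligible probability, no entry is exceptional, $W\le e^L$, and $\sum_t\rho_t\le1$. These three facts give $\prod_tr_t\le e^2$.
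\end{proof}

\subsection{Regularity Conditions}

To construct a synthesizer, we first apply Lemma~\ref{lem:boost}. In the constructions and their analysis, $A,n,\eta,\alpha$ refer to the boosted estimator, while $L$ and $M$ keep their values. Thus
\begin{equation}\label{eq:normal}
\eta n\ge L^2/20,\qquad e^{-L/100}\le\alpha\le1/12.
\end{equation}
This renaming changes our sample bounds only by polylogarithmic factors.

\begin{condition}\label{cond:reg}
The estimator $A$ is $(n,\eta,\alpha,e^{-2L})$-robust for $(P,f)$. The input $X\in\cX^N$ consists of $N/n$ blocks of length $n$. There is a sample $X^\circ\sim P^N$ from which $X$ differs in at most $\eta n/12$ positions of each block.
\end{condition}

A \emph{core algorithm} takes $X\in\cX^N$ and runs for $M$ rounds. In each round it outputs either $\bot$ or a point of $\cY$. A round is \emph{good} if, given the data and the past, it outputs a point with probability at least $1/5$, and the conditional law of that point is within distance $7\alpha$ of $f$.

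\begin{lemma}\label{lem:reduce}
Suppose a core algorithm is $(O(1),O(e^{-L/4}))$-DP, and that under Condition~\ref{cond:reg} all its rounds are good except with negligible probability. Then it yields an $m$-synthesizer that uses $O(N/\eps)$ samples.
\end{lemma}

\begin{proof}
Choose a uniformly random ordered subsample of size $N$ and run the core algorithm on it. Return the first $m$ points it outputs, padding if necessary. Amplification by subsampling gives $(\eps,\delta)$-DP.

The uncorrupted version of the subsample is i.i.d.\ from $P$. In terms of the boosted $\eta$, the input has a corrupted fraction of at most $\eta/24$. By the Chernoff bound for sampling without replacement, a given block has more than $\eta n/12$ corruptions with probability at most $e^{-\eta n/72}$. So Condition~\ref{cond:reg} holds except with negligible probability.

Whenever a round outputs a point, couple that point maximally, given the past, with a fresh draw from $f$. These draws, extended if necessary, form $Y^\circ\sim f^m$. As long as the rounds are good, the number of points output dominates $\mathrm{Bin}(M,1/5)$, which is below $m$ with negligible probability. Likewise, the number of disagreements is dominated by $\mathrm{Bin}(m,7\alpha)$, which exceeds $14\alpha m+\ln(2/\delta)$ with probability at most $\delta/2$. The boosted $\alpha$ is four times the original one, so Definition~\ref{def:synth} is satisfied.
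\end{proof}

\section{Sampling from an Average of Densities}\label{sec:draw}

Let $\cZ=\cY\times(0,\infty)$, with Lebesgue measure on the second factor. Let $\cC$ be the set of functions $h:\cZ\to[0,1]$ with $\int h\le1$. This is a closed convex subset of the unit ball of $L^2(\cZ)$. Unmarked norms are $L^2$ norms.

A density $f$ gives an element $\one_f\in\cC$, the indicator of $\{(y,u):u\le f(y)\}$. For densities $f,g$ and for $h,h'\in\cC$,
\[
\|\one_f-\one_g\|_1=2\,\TV(f,g),\qquad \|h-h'\|^2\le\|h-h'\|_1.
\]
When $h$ is an average of such indicators, $h(z)$ is the fraction of densities that vote for $z$. We suppress points with few votes using
\[
\psi(u)=u\cdot\min\{1,e^{8L(u-1/2)}\}.
\]
Let $\Draw(h)$ be the law that has density $\psi(h(z))/2$ on $\cZ$ and puts its remaining mass on $\bot$. When an algorithm outputs a draw $z=(y,u)$, it keeps only $y$.

\begin{lemma}\label{lem:drawpriv}
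If $h,h'\in\cC$ and $\|h-h'\|_\infty\le L^{-3}$, then $\Draw(h)$ has cost at most $L^4\|h-h'\|^2+e^{-L}$ against $\Draw(h')$.
\end{lemma}

\begin{proof}
Call the two laws $P$ and $Q$, and let $\cB=\{z:h(z)\le1/4\}$. On $\cB$ both functions are at most $3/8$, and $\psi(u)\le ue^{-L}$ for $u\le3/8$. Hence $P(\cB),Q(\cB)\le e^{-L}/2$.

Let $g=\ln(dP/dQ)$ outside $\cB$, and let $g=0$ on $\cB$. On $\cZ\setminus\cB$ both functions are at least $1/8$, and $\ln\psi$ is $9L$-Lipschitz on $[1/8,1]$. So $|g(z)|\le9L|h(z)-h'(z)|$ for all $z\in\cZ$. Since $P(\bot),Q(\bot)\ge1/2$,
\[
|g(\bot)|\le2|P(\bot)-Q(\bot)|\le e^{-L}+4\int_\cZ|g|\,dP\le e^{-L}+18L\min\{L^{-3},\|h-h'\|\}.
\]
It follows that $|g|\le1/L$ everywhere, and that $\E_Pg^2=O(L^2\|h-h'\|^2+e^{-2L})$.

We now use $e^x\le1+x+x^2$ for $|x|\le1$ twice. With $x=-g$ it gives
\[
\E_Pg\le P(\cB^c)-Q(\cB^c)+\E_Pg^2\le e^{-L}/2+\E_Pg^2.
\]
With $x=Lg$ it then gives $\int_{\cB^c}e^{Lg}dP\le1+L\big(e^{-L}/2+(L+1)\E_Pg^2\big)$. This proves the claim, since $L$ is large.
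\end{proof}

\begin{lemma}\label{lem:drawacc}
If $h\in\cC$ and $\|h-\one_f\|_1\le3\alpha$, then any round whose law is within total variation distance $\alpha/4$ of $\Draw(h)$ is good.
\end{lemma}

\begin{proof}
We have $\psi(u)\le u$ and $1-\psi(u)\le2(1-u)$. Therefore $\|\psi(h)-\one_f\|_1\le6\alpha$. Let $\omega$ be twice the restriction of the round's law to $\cZ$. Then $\|\omega-\one_f\|_1\le7\alpha$. So a point is output with probability at least $(1-7\alpha)/2\ge1/5$. Normalizing $\omega$ at most doubles its $L^1$ distance from $\one_f$, and the $\cY$-marginal of $\one_f$ is $f$.
\end{proof}

\section{A Warm Up: Unbounded Computation}\label{sec:warm}

\begin{theorem}\label{thm:warm}
Every density estimator has an $m$-synthesizer that uses
\[
\tO\left(\frac n\eps\left(1+\sqrt{\frac{\alpha m}{\eta n}}+\frac{\sqrt m}{\eta n}\right)\right)
\]
samples.
\end{theorem}

Let $r=\lfloor\eta n/2\rfloor$. For $x\in\cX^n$ and $j\ge0$, let $\cC_j(x)\subseteq\cC$ be the closed convex hull of the functions $\E_A[\one_{A(x')}]$, where $x'$ ranges over datasets within Hamming distance $j$ of $x$. Let $c_j(x)$ be the point of smallest norm in $\cC_j(x)$, and put $a_j(x)=\|c_j(x)\|^2$. Define
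\[
\bar c_j(x)=\begin{cases}c_j(x)&\text{if }a_j(x)\ge1-6\alpha,\\0&\text{otherwise,}\end{cases}
\qquad H(x)=\frac1r\sum_{j=1}^r\bar c_j(x).
\]
The core algorithm uses $B=\lceil L^3(1+\sqrt{\alpha M/r}+\sqrt M/r)\rceil$ blocks. It computes the average $h$ of $H$ over the blocks, and outputs $M$ independent draws from $\Draw(h)$.

\subsection{Privacy}

\begin{lemma}\label{lem:H}
If $x,x'$ differ in one entry, then $\|H(x)-H(x')\|\le\sqrt{12\alpha/r}+5/r$.
\end{lemma}

\begin{proof}
We have $\cC_{j-1}(x)\subseteq\cC_j(x')\subseteq\cC_{j+1}(x)$, so $a_{j-1}(x)\ge a_j(x')\ge a_{j+1}(x)$. If $c$ has the smallest norm in a convex set and $c'$ is another point of that set, then $\|c'-c\|^2\le\|c'\|^2-\|c\|^2$. Hence
\[
\|c_j(x')-c_{j+1}(x)\|^2\le a_{j-1}(x)-a_{j+1}(x).
\]
Pair $\bar c_j(x')$ with $\bar c_{j+1}(x)$ for $j<r$, and pair $\bar c_r(x')$ with $\bar c_1(x)$.

If $j<r$ and $a_{j+1}(x)\ge1-6\alpha$, neither member of the pair is zeroed. The squared distances of these pairs telescope to at most $12\alpha$, so their distances sum to at most $\sqrt{12\alpha r}$. If $j<r$ and $a_{j-1}(x)<1-6\alpha$, both members are zero. At most three pairs remain, and each has distance at most $\sqrt2$.
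\end{proof}

Changing one input therefore moves $h$ by at most $1/B\le L^{-3}$ pointwise, and by at most $(\sqrt{12\alpha/r}+5/r)/B$ in $L^2$. By Lemma~\ref{lem:drawpriv}, the $M$ draws have total cost at most $25/L^2+Me^{-L}\le1$. By Lemma~\ref{lem:comp}, the core algorithm is $(2,O(e^{-L/4}))$-DP.

\subsection{Accuracy}

Assume Condition~\ref{cond:reg}. By Markov's inequality, except with negligible probability, every block of $X^\circ$ has $\fail\le e^{-L}$. Let $x$ be a block of $X$. Every $x'$ within distance $r$ of $x$ is an $\eta$-corruption of the clean block, so
\[
\|\E_A[\one_{A(x')}]-\one_f\|_1\le2\alpha+2e^{-L}\le3\alpha.
\]
By convexity and Fatou's lemma, the same bound holds for every $c\in\cC_r(x)$. Each such $c$ satisfies $\|c\|^2\ge2\langle c,\one_f\rangle-1\ge1-6\alpha$. So no term is zeroed, and $\|h-\one_f\|_1\le3\alpha$. Lemmas~\ref{lem:drawacc} and~\ref{lem:reduce} complete the proof of Theorem~\ref{thm:warm}.

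\medskip
Given $h$, the synthetic points are i.i.d.\ from a distribution within $O(\alpha)$ of $f$. They can therefore be passed to a learner that tolerates only misspecification. Taking $\eta=1/(2n)$ and $m=n$ in Theorem~\ref{thm:warm} gives the bound $\tO(n^{3/2}/\eps)$ mentioned in the introduction.

\section{A Polynomial-Time Synthesizer}\label{sec:main}

This section proves our main technical result.

\begin{theorem}\label{thm:main}
Fix an integer $\ell\ge1$. Every density estimator has an $m$-synthesizer that uses
\[
\tO\left(\frac n\eps\left(m^{1/\ell}+\sqrt{\frac{\alpha m}{\eta n}}\right)\right)
\]
samples and runs in time polynomial in $n,m,1/\alpha,1/\eps$ and $\log(1/\delta)$.
\end{theorem}

We use the parameters
\begin{gather*}
s=\left\lceil M^{1/\ell}+\sqrt{\frac{\alpha M}{\eta n}}\right\rceil,\qquad
\lambda=L^{7(2^\ell-1)},\qquad p=\frac1{s\lambda^4},\qquad N=\frac{2n}{p},\\
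q=\frac1{32\ell^2\lambda^2},\qquad\Lambda=\frac qp-1,\qquad
\tau_j=sL^{7(2^\ell-2^{j-1})}\quad(1\le j\le\ell+1).
\end{gather*}
Here $p$ is the subsampling rate, and $\tau_j$ is the budget of a set of size $j$. The budgets decrease with $j$, and for large $L$ we have
\begin{equation}\label{eq:params}
\tau_1=s\lambda,\qquad\tau_\ell\ge sL^7,\qquad\tau_{\ell+1}=s,\qquad
\frac{\tau_{j+1}}{\tau_j^2}=\frac1{L^7\tau_1},\qquad\Lambda\ge s\lambda L^6.
\end{equation}

\subsection{Subsamples That Avoid Blocked Sets}

A family $\cK$ of subsets of $[N]$ is \emph{sparse} if its members have between $1$ and $\ell$ elements and each index lies in at most $\lambda$ members. A set is \emph{free} if it contains no member of $\cK$. The next lemma is proved in Appendix~\ref{app:shearer}.

\begin{lemma}[Shearer's measure]\label{lem:shearer}
Let $\cK$ be sparse and let $0<a\le q$. There is a unique law $\mu_{a,\cK}$ on subsets $T\subseteq[N]$ such that
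\begin{equation}\label{eq:shearer}
\Pr[U\subseteq T]=\begin{cases}a^{|U|}&\text{if $U$ is free,}\\0&\text{otherwise.}\end{cases}
\end{equation}
It can be sampled to total variation error $\zeta$ in time polynomial in $N,\lambda,1/\zeta$.
\end{lemma}

The probabilities $\Pr[U\subseteq T]$ determine the law of a random set. This has three consequences for $T\sim\mu_{p,\cK}$.
\begin{enumerate}
\item[(S1)] The law of $T\setminus\{i\}$ depends only on the members of $\cK$ that do not contain $i$.
\item[(S2)] The indices outside $\bigcup\cK$ belong to $T$ independently, each with probability $p$.
\item[(S3)] $T$ has the law of $W\cap S$, where $W\sim\mu_{q,\cK}$, and $S$ is independent of $W$ and contains each index independently with probability $p/q$.
\end{enumerate}

Let $X_{[T]}\in\cX^n$ consist of the entries of $X$ at the first $n$ indices of $T$, padded with a fixed point if $|T|<n$. Define
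\[
F(T)=\E_A\big[\one_{A(X_{[T]})}\big]\in\cC.
\]
Given a sparse family $\cK$, we measure the joint effect of a set $U$ by
\[
v_U=\E_{T\sim\mu_{p,\cK}}\sum_{I\subseteq U}(-1)^{|I|}F(T\setminus I).
\]
Thus $v_\emptyset=\E F(T)$, and $v_{\{i\}}$ is the change in this average when $i$ is removed. For nonempty $U$ and $R$, define
\[
c_U=\Lambda\lambda^{|U|-1}\|v_U\|^2,\qquad e_R=\sum_{U\supseteq R,\ |U|\le\ell}c_U.
\]
We call $e_R$ the \emph{charge} to $R$. The next lemma holds for every function $F$ with values in $\cC$.

\begin{lemma}\label{lem:charge}
\begin{enumerate}
\item[(a)] If $R\in\cK$, then $e_R=0$.
\item[(b)] For every $g\in L^2(\cZ)$, we have $\sum_{U\ne\emptyset}c_U\le\E\|F(T)-g\|^2$. In particular, $\sum_{U\ne\emptyset}c_U\le1$.
\item[(c)] $\sum_{|U|=\ell+1}c_U\le1/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The alternating sum in $v_U$ cancels unless $U\subseteq T$. If $U\supseteq R\in\cK$, that event has probability zero. This proves (a).

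For the other parts, use (S3) and put $\kappa=p/q$, so that $\Lambda=(1-\kappa)/\kappa$. Fix $W$ and let $\phi(S)=F(W\cap S)-g$. The functions
\[
\chi_U(S)=\prod_{i\in U}\frac{\one[i\in S]-\kappa}{\sqrt{\kappa(1-\kappa)}}
\]
are orthonormal. Conditioning on the coordinates other than $i$ shows that $\E[\phi(S)-\phi(S\setminus\{i\})]=\Lambda^{-1/2}\E[\phi\chi_{\{i\}}]$. Applying this in each coordinate of $U$ gives
\[
\E_S\sum_{I\subseteq U}(-1)^{|I|}\phi(S\setminus I)=\Lambda^{-|U|/2}\,\E_S[\phi\chi_U].
\]
For $U\ne\emptyset$, the average of the left side over $W$ is $v_U$. Bessel's inequality for each $W$, followed by Jensen's inequality, yields
\[
\sum_{U\ne\emptyset}\Lambda^{|U|}\|v_U\|^2\le\E\|F(T)-g\|^2.
\]
Part (b) follows from $\lambda\le\Lambda$. Part (c) follows by taking $g=0$, since $(\lambda/\Lambda)^\ell\le s^{-\ell}\le1/M$.
\end{proof}

\subsection{The Algorithm}

We first describe a version that uses exact expectations. A superscript $t$ indicates a quantity computed from the family $\cK_t$. A \emph{dyadic interval} is a set $\{a2^b+1,\dots,(a+1)2^b\}\subseteq[M]$. Such intervals have at most $L$ different lengths, and the binary expansion of $t$ partitions $[t]$ into at most $L$ of them.

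\medskip\noindent\textbf{Algorithm 1.} Set $\cK_1=\emptyset$. For $t=1,\dots,M$:
\begin{enumerate}
\item If $\cK_t$ is not sparse, \emph{abort}: output $\bot$ in this and all remaining rounds.
\item Output a draw $z_t\sim\Draw(v^t_\emptyset)$.
\item For each $R\subseteq[N]$ with $1\le|R|\le\ell$, and each dyadic interval $I$ that ends at $t$, draw a counter
\[
w_{R,I}\sim\cN\Big(\sum_{u\in I}e_R^u,\ \sigma_R^2\Big),\qquad\text{where }\sigma_R=\tau_{|R|}/L^2.
\]
\item \emph{Block} $R$ if its counters, summed over the dyadic partition of $[t]$, reach $\tau_{|R|}$. Let $\cK_{t+1}$ be the family of all sets blocked so far.
\end{enumerate}
The \emph{transcript} consists of all draws and counters. It has at most $3MN^\ell$ entries and determines the families $\cK_t$. The counters and the blocked sets are never released.

\subsection{Privacy}

Fix an index $i$. We compare the real run with a hybrid run whose output almost does not depend on $X_i$. Primed quantities are computed from the same family $\cK_t$, but with $F'(T)=F(T\setminus\{i\})$ in place of $F$. From the definition of $v_U$,
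\begin{equation}\label{eq:prime}
v'_U=v_U-v_{U\cup\{i\}}\quad\text{if }i\notin U,\qquad v'_U=0\quad\text{if }i\in U.
\end{equation}
The \emph{hybrid run} follows Algorithm 1 with two changes. It draws from $\Draw(v'_\emptyset)$, and it charges $e'_R$ to each set $R$ with $i\notin R$. Sets that contain $i$ are still charged $e_R$.

A run of either kind is \emph{quiet} if every counter is within $2\sqrt L\,\sigma_R$ of its conditional mean in that run. Each run is quiet except with negligible probability. Write $E_R=\sum_te^t_R$ and $E'_R=\sum_te'^{\,t}_R$, with sums over the rounds executed so far.

\begin{lemma}\label{lem:inv}
At every time in a quiet run, real or hybrid, the total amount charged to any $R$ is at most $2\tau_{|R|}$. If $R$ is blocked, this total is at least $\tau_{|R|}/2$. A quiet run does not abort.
\end{lemma}

\begin{proof}
The sum in Step 4 is within $2L^{3/2}\sigma_R\le\tau_{|R|}/4$ of the total charge. This gives the lower bound for blocked sets. It also shows that an unblocked set has total charge at most $5\tau_{|R|}/4$. By Lemma~\ref{lem:charge}, applied to $F$ or $F'$, one round charges at most $1$, and blocked sets are charged nothing. The upper bound follows.

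Consider the real run and an index $u$. Each $c_U$ contributes to at most $2^\ell$ charges, so
\[
\sum_{R\ni u}E_R\le2^\ell E_{\{u\}}\le2^{\ell+1}\tau_1.
\]
Thus $u$ lies in at most $2^{\ell+2}\tau_1/\tau_\ell\le\lambda/2$ blocked sets.

In the hybrid run, the same calculation for $u=i$ shows that at most $\lambda/2$ blocked sets contain $i$. For $u\ne i$, the calculation with primed charges shows that at most $\lambda/2$ blocked sets contain $u$ but not $i$. So the family stays sparse in both runs.
\end{proof}

\begin{lemma}\label{lem:hybrid}
On every input, the real and hybrid transcripts are $(2,O(e^{-L/4}))$-close.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:comp} in both directions. Given the same prefix, the two runs have the same family $\cK_t$ and make the same decision about aborting. By Lemma~\ref{lem:inv}, a quiet transcript of either run satisfies
\begin{equation}\label{eq:inv}
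E_R\le2\tau_{|R|}\quad\text{if }i\in R,\qquad\min\{E_R,E'_R\}\le2\tau_{|R|}\quad\text{if }i\notin R.
\end{equation}
Our cost bounds are symmetric in the two runs. It therefore suffices to show that they sum to at most $1$ under~\eqref{eq:inv}.

\smallskip\noindent\emph{The draws.} We have $v_\emptyset-v'_\emptyset=v_{\{i\}}$ and $\|v_{\{i\}}\|_\infty\le\Pr[i\in T]\le p\le L^{-3}$. Also,
\[
\sum_t\|v^t_{\{i\}}\|^2\le E_{\{i\}}/\Lambda\le2\tau_1/\Lambda\le2/L^6.
\]
By Lemma~\ref{lem:drawpriv}, the draws cost at most $2/L^2+Me^{-L}\le1/2$ in total.

\smallskip\noindent\emph{The counters.} Counters of sets that contain $i$ have the same conditional law in both runs, and cost nothing. For $R$ with $i\notin R$ and $|R|\le\ell$, including $R=\emptyset$, define
\[
J_R=\sum_t\ \sum_{U\supseteq R\cup\{i\},\ |U|\le\ell+1}c_U^t.
\]
The terms with $|U|=\ell+1$ sum to at most $1$, by Lemma~\ref{lem:charge}(c). The other terms sum to $E_{R\cup\{i\}}$ if $|R|<\ell$, and are absent if $|R|=\ell$. Hence
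\begin{equation}\label{eq:J}
J_R\le3\tau_{|R|+1},\qquad\sum_RJ_R\le2^\ell J_\emptyset\le3\cdot2^\ell\tau_1.
\end{equation}

Fix such an $R$ of size $j\ge1$, and let $\Delta_R=\sum_t|e_R^t-e'^{\,t}_R|$. The sets $U$ that contain $i$ contribute at most $J_R$ to $\Delta_R$. For the remaining sets, consider the vectors $a=(\sqrt{c_U^t})$ and $a'=(\sqrt{c'^{\,t}_U})$, indexed by $t$ and by the sets $U\supseteq R$ with $i\notin U$ and $|U|\le\ell$. By~\eqref{eq:prime},
\[
\Big|\sqrt{c_U^t}-\sqrt{c'^{\,t}_U}\Big|^2\le\Lambda\lambda^{|U|-1}\|v^t_{U\cup\{i\}}\|^2=c^t_{U\cup\{i\}}/\lambda.
\]
So $\|a-a'\|^2\le J_R/\lambda$. By~\eqref{eq:inv}, one of $a,a'$ has norm at most $\sqrt{2\tau_j}$. The Cauchy--Schwarz inequality now gives
\[
\Delta_R\le J_R+\|a-a'\|\,\|a+a'\|\le2J_R+\sqrt{8\tau_jJ_R/\lambda}.
\]
Since $\tau_j/\lambda\le s\le\tau_{j+1}$, the first bound in~\eqref{eq:J} yields
\[
\Delta_R^2\le8J_R^2+16\tau_jJ_R/\lambda\le40\,\tau_{j+1}J_R.
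\]

Dyadic intervals of a fixed length are disjoint. So the squared differences between the means of all counters of $R$ sum to at most $L\Delta_R^2$. By~\eqref{eq:params}, these counters cost at most
\[
\frac{L^2\Delta_R^2}{\sigma_R^2}\le\frac{40L^6\tau_{j+1}J_R}{\tau_j^2}=\frac{40J_R}{L\tau_1}.
\]
Summing over $R$ with~\eqref{eq:J}, all counters together cost at most $120\cdot2^\ell/L\le1/2$.
\end{proof}

\begin{lemma}\label{lem:priv}
Algorithm 1 is $(4,O(e^{-L/4}))$-DP.
\end{lemma}

\begin{proof}
Let $X,X'$ differ only at $i$. Consider the part of a hybrid transcript that consists of the draws and of the counters of sets not containing $i$. This part determines which sets not containing $i$ are blocked. By (S1), it therefore determines the law of $T\setminus\{i\}$ in each round. Together with the data outside position $i$, that law determines all primed quantities.

Until an abort, this part of the transcript thus evolves by a rule that involves neither $X_i$ nor the other counters. So the hybrid runs on $X$ and $X'$ can be coupled to give identical outputs unless one of them aborts. That event has negligible probability by Lemma~\ref{lem:inv}. Applying Lemma~\ref{lem:hybrid} to both inputs finishes the proof.
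\end{proof}

\subsection{Accuracy}

\begin{lemma}\label{lem:acc}
Under Condition~\ref{cond:reg}, except with negligible probability, Algorithm 1 does not abort and $\|v_\emptyset^t-\one_f\|_1\le3\alpha$ for all $t$.
\end{lemma}

\begin{proof}
Let $T^\circ$ contain each index independently with probability $p$. Since $pN=2n$, we have $\Pr[|T^\circ|<n]\le e^{-n/4}$. For any fixed $T^\circ$ of size at least $n$, the dataset $X^\circ_{[T^\circ]}$ has law $P^n$. By Markov's inequality, with probability at least $1-e^{-L}$ over $X^\circ$,
\begin{equation}\label{eq:goodsample}
\E_{T^\circ}\Big[\fail\big(X^\circ_{[T^\circ]}\big)\,\one[|T^\circ|\ge n]\Big]\le e^{-L}.
\end{equation}
Fix such an $X^\circ$ and the input $X$. They differ on a set $S$ of at most $\eta N/12$ positions.

We claim that every sparse $\cK$ whose union $K$ has at most $\eta N/12$ elements satisfies
\begin{equation}\label{eq:var}
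\E_{T\sim\mu_{p,\cK}}\|F(T)-\one_f\|_1\le3\alpha.
\end{equation}
By (S2), we can couple $T$ and $T^\circ$ so that they agree outside $K$. Inserting or deleting one index changes the multiset $X_{[T]}$ by at most one replacement. So, up to order, $X_{[T]}$ results from $X^\circ_{[T^\circ]}$ by at most
\[
|T\cap K|+|T^\circ\cap K|+|T^\circ\cap S|
\]
replacements. Each term has mean at most $\eta n/6$. By the Chernoff bound, each exceeds $\eta n/3$ with probability at most $e^{-\eta n/18}$. This bound applies to the first term because~\eqref{eq:shearer} gives $\E(1+u)^{|T\cap K|}\le(1+up)^{|K|}$ for $u\ge0$.

Together with~\eqref{eq:normal} and~\eqref{eq:goodsample}, this shows that $A(X_{[T]})$ is within $\alpha$ of $f$ except with probability $2e^{-L}$. The left side of~\eqref{eq:var} is therefore at most $2\alpha+4e^{-L}\le3\alpha$, as claimed.

Now consider a quiet run. We show by induction that $|\bigcup\cK_t|\le\eta N/12$ for all $t$. Suppose this holds through round $t$. By Lemma~\ref{lem:charge}(b) with $g=\one_f$, and by~\eqref{eq:var}, each of those rounds has $\sum_Uc_U\le3\alpha$. Hence $\sum_RE_R\le3\cdot2^\ell\alpha M$. Each blocked set has at most $\ell$ elements and has been charged at least $\tau_\ell/2$. Therefore
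\[
\Big|\bigcup\cK_{t+1}\Big|\le\frac{6\ell\,2^\ell\alpha M}{sL^7}\le\frac{\alpha M}{s}\le\eta ns\le\frac{\eta N}{12},
\]
where we used $s^2\ge\alpha M/(\eta n)$ and $N=2ns\lambda^4$. So~\eqref{eq:var} holds in every round, and the lemma follows by convexity.
\end{proof}

\subsection{Putting It All Together}

The expectations in Algorithm 1 can be estimated by sampling. Appendix~\ref{app:impl} proves the following.

\begin{lemma}\label{lem:impl}
Let $\xi=\alpha/(30MN^\ell)$. Given any input and any prefix of a transcript, one can in polynomial time generate the next entry from a law that is $(\xi,O(e^{-L}))$-close to its law in Algorithm 1.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Generate each entry of the transcript by Lemma~\ref{lem:impl}, with fresh randomness. This takes polynomial time. By composition, on every input the resulting transcript is $(1,O(e^{-L/4}))$-close to that of Algorithm 1.

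By Lemma~\ref{lem:priv}, the implementation is therefore $(6,O(e^{-L/4}))$-DP. The conclusion of Lemma~\ref{lem:acc} is an event determined by the input and the transcript, so it still fails with only negligible probability. Each implemented draw is within total variation distance $\alpha/4$ of $\Draw(v_\emptyset^t)$. On that event, all rounds are thus good by Lemma~\ref{lem:drawacc}. Lemma~\ref{lem:reduce} gives a synthesizer that uses $O(N/\eps)=O(ns\lambda^4/\eps)$ samples, which is the stated bound.
\end{proof}

\section{Estimation and Mixtures of Gaussians}

We now return to the original, unboosted parameters.

\begin{lemma}\label{lem:two}
Let $A$ be an $(n,\eta,\alpha)$-robust density estimator for $(P,f)$. Let $A_2$ be $(m,\eta_2,\alpha_2)$-robust for $(f,\theta)$, in either metric space, with $\eta_2\ge1200\alpha$. Then there is an $(\eps,\delta)$-DP algorithm that, on $(\eta/240)$-corrupted samples from $P$, has error at most $4\alpha_2$ with probability at least $1-\delta$. It can be taken to have the sample complexity of Theorem~\ref{thm:warm}, or the sample complexity and running time of Theorem~\ref{thm:main}.
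\end{lemma}

\begin{proof}
Boost $A_2$ by Lemma~\ref{lem:boost}. It then uses $m'=L^2m$ points and tolerates $\eta_2m'/10$ replacements. Run it on the output of an $m'$-synthesizer for $A$ with parameter $\delta/2$. We have $60\alpha m'\le\eta_2m'/20$. Since $\eta_2m\ge1/2$, we also have $\ln(4/\delta)\le\eta_2m'/20$. So the synthetic dataset is a tolerable corruption of a sample from $f$, except with probability $\delta/2$. Privacy is preserved by post-processing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $A$ be the estimator for $\eta=\alpha$, and let $A_2$ be the estimator for a large enough constant multiple of $\alpha$. Apply Lemma~\ref{lem:two} with $m=n$. Theorem~\ref{thm:main} with $\ell=\lceil1/\gamma\rceil$ gives (a). Theorem~\ref{thm:warm} gives the bound $\tO((n+\sqrt n/\alpha)/\eps)$, which implies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
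We use the following result on robust mean estimation~\cite{DKK17}. There are absolute constants $\eta_0,C_0>0$ and a polynomial-time estimator that, given $\sigma$, is $(\tO(D),\eta_0,C_0\sigma)$-robust for $(\cN(\theta,\sigma^2I),\theta)$, for every $\theta\in\R^D$. Take this estimator as $A_2$, with $\sigma=1200\alpha/\eta_0$.

Turn $A$ into a density estimator by mapping its output $\hat\theta$ to $\cN(\hat\theta,\sigma^2I)$. Since
\[
\TV\big(\cN(\hat\theta,\sigma^2I),\cN(\theta,\sigma^2I)\big)\le\|\hat\theta-\theta\|_2/\sigma,
\]
this density estimator is $(n,\eta,\eta_0/1200)$-robust for $(P,\cN(\theta,\sigma^2I))$. Lemma~\ref{lem:two} with $m=\tO(D)$ and $\ell=\lceil1/\gamma\rceil$ gives error $4C_0\sigma=O(\alpha)$, with the stated sample complexity.
\end{proof}

Recall that the Yatracos dimension of a class $\mathcal F$ is the VC dimension of the sets $\{f>g\}$ with $f,g\in\mathcal F$. The next corollary covers every class for which this dimension is finite.

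\begin{corollary}\label{cor:vc}
Let $\mathcal S$ be a family of sets of VC dimension at most $V$, where $V\ge1$. Suppose that
\[
\TV(f,g)\le\sup_{S\in\mathcal S}|f(S)-g(S)|+2\alpha\qquad\text{for all }f,g\in\mathcal F.
\]
Then there is an $(\eps,\delta)$-DP algorithm that uses $\tO(V/\alpha^2\eps)$ samples and has the following guarantee. On $(\alpha/240)$-corrupted samples from any $P$ within distance $\alpha$ of some $f\in\mathcal F$, it outputs a member of $\mathcal F$ within distance $O(\alpha)$ of $P$, with probability at least $1-\delta$.
\end{corollary}

\begin{proof}
Use the minimum distance estimator~\cite{DL01}. It returns a $g\in\mathcal F$ that minimizes, up to $\alpha$, the largest discrepancy over $\mathcal S$ between $g$ and the empirical measure.

With $n=\Theta(V/\alpha^2)$ samples, the clean empirical measure is within $\alpha$ of $P$ on all of $\mathcal S$ with probability at least $9/10$. After an $\eta$-corruption, $f$ then has discrepancy at most $2\alpha+\eta$, and $g$ has discrepancy at most $3\alpha+\eta$. So the estimator is $(n,\eta,7\alpha+2\eta)$-robust for both $(P,f)$ and $(f,f)$, for every $\eta$. Apply Lemma~\ref{lem:two} and Theorem~\ref{thm:warm} with $m=n$, $\eta=\alpha$ and $\eta_2=1200\cdot9\alpha$.
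\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gmm}]
We construct a family $\mathcal S$ for Corollary~\ref{cor:vc}. Write two mixtures as $f=\sum_{j\le k}e^{a_j}$ and $g=\sum_{k<j\le2k}e^{a_j}$, where the $a_j$ are quadratic polynomials. Let $a^*=\max_ja_j$ pointwise, let $J=\lceil k/\alpha\rceil$, and put $b_j=\lfloor Je^{a_j-a^*}\rfloor$. Include in $\mathcal S$ the set
\[
S=\Big\{x:\sum_{j\le k}b_j(x)>\sum_{j>k}b_j(x)\Big\}.
\]
The difference of these two sums is within $k$ of $J(f-g)e^{-a^*}$. So wherever $S$ disagrees with $\{f>g\}$, we have $|f-g|\le\alpha e^{a^*}\le\alpha(f+g)$. It follows that $f(S)-g(S)\ge\TV(f,g)-2\alpha$.

Membership of $x$ in $S$ is determined by the $4k^2J$ inequalities $a_j(x)-a_{j'}(x)\ge\ln(b/J)$, for $j,j'\in[2k]$ and $b\in[J]$. These are affine in the $W=O(kd^2)$ coefficients of the polynomials. By the usual count of cells in a hyperplane arrangement, $\mathcal S$ induces at most $O(rk^2J/W)^W$ patterns on $r\ge W$ points. Its VC dimension is therefore $O(kd^2\log(2k/\alpha))$.
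\end{proof}

This proof uses only that the logarithms of the weighted components lie in a linear space. It therefore gives the bound $\tO(kD/\alpha^2\eps)$ for mixtures of $k$ members of any $D$-parameter exponential family.

\appendix

\section{Boosting a Robust Estimator}\label{app:boost}

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Randomly permute the input, cut it into $g=L^2$ blocks, and run $A$ on each block. Estimate all pairwise distances between the outputs to within $\alpha/2$. Return an output whose median estimated distance to all $g$ outputs is smallest. For densities, the identity $\TV(f,f')=\E_{y\sim f}(1-f'(y)/f(y))_+$ gives these estimates in polynomial time, with total failure probability $e^{-3L}$.

Under any $(\eta/10)$-corruption, at most $g/10$ blocks have more than $\eta n$ replacements. Given the data and the permutation, the other blocks fail independently, each with probability at most the value of $\fail$ on the corresponding clean block. These bounds do not depend on the corruption, and the clean blocks are i.i.d. By Hoeffding's inequality, fewer than $0.3g$ of these blocks fail, except with probability $e^{-0.08g}$.

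In that case at least $0.6g$ outputs are within $\alpha$ of the target. Each of them has median estimated distance at most $5\alpha/2$. So the returned output is within $3\alpha$ of at least half of the outputs, and one of those is within $\alpha$ of the target.
\end{proof}

\section{Existence and Sampling of Shearer's Measure}\label{app:shearer}

\begin{proof}[Proof of Lemma~\ref{lem:shearer}]
We allow families with repeated members, counted with multiplicity. For a sparse family $H$ on a ground set $V$, and for $e\subseteq V$ with $1\le|e|\le\ell$, define
\[
Z(H)=\sum_{U\text{ free}}(-a)^{|U|},\qquad\pi_H(e)=\frac1{Z(H)}\sum_{U\supseteq e,\ U\text{ free}}(-a)^{|U|}.
\]
Then
\begin{equation}\label{eq:Z}
Z(\emptyset)=(1-a)^{|V|},\qquad Z(H+e)=Z(H)(1-\pi_H(e)).
\end{equation}

\smallskip\noindent\emph{Positivity.} We show by induction on $|H|$ that $Z(H)>0$ and $|\pi_H(e)|\le4a$. The first claim follows from~\eqref{eq:Z} and the induction hypothesis. If $e$ is not free, then $\pi_H(e)=0$.

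Otherwise, let $g_1,\dots,g_r$ be the members of $H$ that meet $e$, so that $r\le\ell\lambda$. Let $H_0$ consist of the other members, and put
\[
H_j=H_0+g_1+\dots+g_j,\qquad H'_j=H_0+(g_1\setminus e)+\dots+(g_j\setminus e).
\]
A set $U\supseteq e$ is free for $H$ exactly when $U\setminus e$ is free for $H'_r$. No member of $H'_r$ meets $e$. So the sum in $\pi_H(e)$ equals $(-a/(1-a))^{|e|}Z(H'_r)$. By~\eqref{eq:Z},
\begin{equation}\label{eq:rec}
\pi_H(e)=\Big(\frac{-a}{1-a}\Big)^{|e|}\prod_{j=1}^r\frac{1-\pi_{H'_{j-1}}(g_j\setminus e)}{1-\pi_{H_{j-1}}(g_j)}.
\end{equation}
Every family on the right is sparse and has fewer members than $H$. Whenever all the values of $\pi$ on the right lie in $[-4a,4a]$, the right side has magnitude at most $\frac a{1-a}e^{10a\ell\lambda}\le2a$. This completes the induction.

\smallskip\noindent\emph{Computation.} The right side of~\eqref{eq:rec} has at most $b=2\ell\lambda$ arguments. When they lie in $[-4a,4a]$, each partial derivative has magnitude at most $4a\le1/(2b^2)$. So each level of the recursion shrinks errors by a factor of at least $b$. Stopping at depth $t$ and returning $0$ there gives error at most $b^{-t}$, using $O(b^t)$ calls. By~\eqref{eq:Z}, we can thus compute $Z(H)$ to relative error $\zeta$ in time polynomial in $|V|,\lambda,1/\zeta$.

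\smallskip\noindent\emph{The measure.} By M\"obius inversion, a unique signed measure $\mu$ satisfies~\eqref{eq:shearer}. Taking $U=\emptyset$ shows that it has total mass $1$. Let $S\subseteq V\subseteq[N]$. By inclusion--exclusion, $\mu(T\cap V=S)$ is zero if $S$ is not free, and otherwise
\[
\mu(T\cap V=S)=a^{|S|}Z(H),\qquad\text{where }H=\{g\setminus S:g\in\cK,\ g\subseteq V\}
\]
is a sparse family on $V\setminus S$. Taking $V=[N]$ shows that $\mu$ is nonnegative. Taking $V=[j]$ gives all prefix probabilities to relative error $O(\zeta/N)$. We can therefore sample $T$ one index at a time, with total variation error at most $\zeta$.
\end{proof}

\section{Implementing the Algorithm}\label{app:impl}

\begin{proof}[Proof of Lemma~\ref{lem:impl}]
Let $\zeta=\xi/L^2$, and note that $\zeta\ge e^{-L}$. The prefix determines all the families $\cK_u$ so far. We sample from their measures using Lemma~\ref{lem:shearer}.

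\smallskip\noindent\emph{Counters.} For independent $T,T'\sim\mu_{p,\cK_u}$,
\[
\|v_U^u\|^2=\sum_{I,I'\subseteq U}(-1)^{|I|+|I'|}\,\E\langle F(T\setminus I),F(T'\setminus I')\rangle.
\]
Moreover, $\langle\one_f,\one_g\rangle=\E_{y\sim f}\min\{1,g(y)/f(y)\}$ for densities $f,g$. So each term is the mean of a $[0,1]$-valued variable that we can generate with two calls to $A$.

The mean of a counter is a combination of polynomially many such terms, with polynomially bounded coefficients. We can therefore estimate it to within $\zeta$ in polynomial time, with failure probability $e^{-L}$. We then add the Gaussian noise. Since $\sigma_R\ge1$, the Gaussian tail bound shows that the resulting law is $(O(L\zeta),O(e^{-L}))$-close to the exact one.

\smallskip\noindent\emph{Draws.} Let $h=v_\emptyset^t$ and $J=\lceil3L/\zeta^2\rceil$. Sample $T_1,\dots,T_J$ independently from $\mu_{p,\cK_t}$, each to total variation error $\zeta$. Put
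\[
f_j=A(X_{[T_j]}),\qquad\tilde h=\frac1J\sum_j\one_{f_j},\qquad\bar h=\E\tilde h.
\]
Then $\int\bar h=1$, and $|\bar h-h|\le\zeta$ pointwise.

We sample from $\Draw(\tilde h)$ exactly. Pick $j$ uniformly, draw $y\sim f_j$, and draw $u$ uniformly from $(0,f_j(y)]$. Accept $z=(y,u)$ with probability $\psi(\tilde h(z))/(2\tilde h(z))$, and otherwise return $\bot$. The overall output has density $\E\psi(\tilde h(z))/2$ on $\cZ$. We compare this with $\psi(h(z))/2$ on two regions.

Suppose $h(z)>1/4$. By Hoeffding's inequality, $|\tilde h(z)-h(z)|\le2\zeta$ except with probability $2e^{-6L}$. Also $\psi(h(z))\ge e^{-2L}/4$, and $\ln\psi$ is $9L$-Lipschitz on $[1/8,1]$. Hence $\E\psi(\tilde h(z))=(1\pm O(L\zeta))\psi(h(z))$.

Suppose $h(z)\le1/4$. We have $\psi(\tilde h)\le\tilde h\cdot(e^{-L}+\one[\tilde h>3/8])$. Even conditioned on any one $f_j$, the event $\tilde h(z)>3/8$ has probability at most $e^{-L}$. Expanding the factor $\tilde h$ as an average over $j$ gives $\E\psi(\tilde h(z))\le2e^{-L}\bar h(z)$. So both laws give this region mass at most $e^{-L}$.

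Finally, both laws give $\bot$ probability at least $1/2$. By the two cases above, these probabilities differ by $O(L\zeta)$. The laws are therefore $(O(L\zeta),O(e^{-L}))$-close, and $O(L\zeta)\le\xi$ for large $L$.
\end{proof}

\end{document}
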